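# The Asymptotic Nonnegative Rank Is Uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** The asymptotic nonnegative rank of a matrix is the growth rate of the nonnegative rank of its Kronecker powers. Its logarithm is the exact Rényi common information of order zero. It is shown that no algorithm approximates the asymptotic nonnegative rank to within any constant factor, even for matrices of positive integers. More generally, the exact Rényi common information of a pair of finite sources is uncomputable at every rational order below one half, although it has a single-letter formula at order one.

## 1. Introduction

Many rates in information theory are defined as limits over the blocklength, and one hopes to replace the limit by a finite optimization. We study two such limits.

The nonnegative rank $\operatorname{rank}_+(A)$ of a nonnegative matrix $A$ is the least number of nonnegative rank-one matrices that sum to $A$. The *asymptotic nonnegative rank* is

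$$\widetilde R_+(A)\triangleq\lim_{n\to\infty}\operatorname{rank}_+(A^{\otimes n})^{1/n}.\tag{1}$$

For a joint probability mass function (PMF) $P$ over finite alphabets, the *exact Rényi common information* of order $\alpha$ is

$$T_\alpha(P)\triangleq\lim_{n\to\infty}\frac1n\inf_{X^n-W-Y^n}H_\alpha(W),\tag{2}$$

where $(X^n,Y^n)$ is IID according to $P$, the variable $W$ takes finitely many values, and $H_\alpha$ is the Rényi entropy. In particular, $T_0(P)=\log\widetilde R_+(P)$.

Formulas for $T_\alpha$ are known at $\alpha=\infty$ [2] and $\alpha=1$ [6]. Determining $T_0$, or equivalently $\widetilde R_+$, has been an open problem [2–5]. We settle it in the negative: for every rational $\alpha\in[0,\frac12)$, the function $T_\alpha$ is uncomputable. No algorithm can even list lower bounds that converge to it.

Like Lapidoth and Pfister [1], we optimize a Rényi divergence over both factors of a product PMF. For a positive square matrix $B$, let

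$$\Phi(B)\triangleq\max\Big\{\sum_xf(x)g(x):\ f,g\ge0,\ \ f(x)g(y)\le B(x,y)\ \ \forall x,y\Big\}.\tag{3}$$

Equivalently,

$$-\log\Phi(B)=\min_{Q_X,Q_Y}\Big[D_\infty(Q_XQ_Y\|B)-\log\sum_xQ_X(x)Q_Y(x)\Big].\tag{4}$$

The measures of [1] are additive, but (4) is not. We first build matrices whose common information reveals the growth of $\Phi(B^{\otimes n})$. As in [1], the analysis passes to Shannon quantities by a variational formula, and it removes one component of a pair by fixing an extremal value. We then choose $B$ so that good products in (3) must match up the $n$ coordinates according to a finite action of a free group. Whether suitable actions exist is undecidable [7,8].

Section 2 reviews earlier work, and Section 3 explains what (1) and (2) measure. Section 4 collects our tools. The results are stated in Section 5 and proved in Section 6.

## 2. Related Work

If a small error in total variation is allowed, the limit (1) is governed by Wyner's common information [9], as shown by Braun, Jain, Lee, and Pokutta [10]. Kumar, Li, and El Gamal [11] studied $T_1$. Yu and Tan [2] introduced the other orders, evaluated $T_\infty$, and bounded $T_1$. Yu [6] recently obtained a single-letter formula for $T_1$ for all finite sources.

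For order zero, the closest work is that of Chee, Le, and Ta [4]. They express $\widetilde R_+$ as a maximum over an asymptotic spectrum (see Section 3), but this duality does not provide an explicit list of the spectrum.

The nonnegative rank itself is computable [12], NP-hard [13], and not multiplicative [14]. Wyner's common information and the one-shot common entropy are NP-hard to compute [15]. Undecidability is known for other problems in information theory, such as network coding [16] and the capacity of channels with memory [17]. Here there are only two terminals, and the source is memoryless.

Our source of undecidability is the theorem of Bowen, Chapman, Lubotzky, and Vidick [7,8], which builds on $\mathsf{MIP}^*=\mathsf{RE}$ [18]. Several other ingredients also have precedents:

- Lemma 1 treats a lopsided version of the unique-disjointness matrix [19]. It uses the direct-sum method of [20], which was applied to the nonnegative rank in [21,22].
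- Lemma 3 uses Reed–Solomon fingerprints. It absorbs a small signed error into a positive term, as is done in $\epsilon$-sensitive monotone computation [23].
- Pairing a kernel with its negative in Section 6.2 resembles pairing a graph with its complement in zero-error coding [24].
- The Gaussian observation in Lemma 6 is Eldan's stochastic localization, in the form given in [25].

## 3. Operational Meanings

### 3.1. Exact Simulation and $T_\alpha$

Suppose that two terminals with private randomness must generate $P^{\otimes n}$ exactly from a common variable $W$. The least rate at which $W$ can be described by a fixed-length code is $T_0(P)$ [2]. Likewise, if $A$ is a channel matrix, then $\log\widetilde R_+(A)$ is the least fixed-length rate needed to simulate the channel exactly without shared randomness [5].

Suppose instead that $W$ is described by a prefix-free code of length $\ell(W)$, at cost $\frac1t\log\operatorname E[2^{t\ell(W)}]$. By Campbell's theorem [26], the optimal cost per symbol is $T_{1/(1+t)}(P)$. Our result covers every rational $t>1$.

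### 3.2. The Asymptotic Spectrum and $\widetilde R_+$

A *spectral point* is a function on nonnegative matrices that is additive under direct sums, multiplicative under Kronecker products, equal to one on the matrix $(1)$, and nonincreasing under left and right multiplication by nonnegative matrices. The ordinary rank is an example. By [4], $\widetilde R_+(A)$ is the largest value that a spectral point takes at $A$. Corollary 1 shows that no effective list of spectral points suffices for this duality.

## 4. Preliminaries

Logarithms are to base two, and $[n]\triangleq\{1,\dots,n\}$. We write $\mathsf I$ and $\mathsf J$ for identity and all-one matrices. The *mass* $\|A\|_1$ of a nonnegative matrix is the sum of its entries. Throughout, $\alpha\in[0,\frac12)$ is a fixed rational number.

Define

$$\rho_\alpha(A)\triangleq\inf\sum_w\|A_w\|_1^\alpha,\qquad \gamma_\alpha(A)\triangleq\lim_{n\to\infty}\frac1n\log\rho_\alpha(A^{\otimes n}),\tag{5}$$

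where the infimum is over all ways of writing $A$ as a finite sum of nonzero nonnegative rank-one matrices $A_w$. The function $\rho_\alpha$ is subadditive, and it is submultiplicative under Kronecker products. Hence the limit exists for $A\ne0$. Decompositions of a PMF correspond to Markov chains $X-W-Y$ with $P_W(w)=\|A_w\|_1$, so

$$(1-\alpha)\,T_\alpha(A/\|A\|_1)=\gamma_\alpha(A)-\alpha\log\|A\|_1.\tag{6}$$

We use Gibbs' variational inequality: for a finite random variable $Z$ and a function $\varphi\ge0$,

$$\log\sum_z\varphi(z)\ge H(Z)+\operatorname E[\log\varphi(Z)].\tag{7}$$

**Proposition 1** (Ahlswede's covering lemma [27]). *Let $S$ be a nonempty subset of a type class $\mathcal T$. Then $\mathcal T$ is covered by at most $(1+\ln|\mathcal T|)\,|\mathcal T|/|S|$ images of $S$ under permutations of the coordinates.*

*Proof.* Draw $\lfloor(|\mathcal T|/|S|)\ln|\mathcal T|\rfloor+1$ permutations independently and uniformly. The expected number of uncovered words is less than one. ∎

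**Proposition 2.** *Let $0<\delta\le\frac1{12}$, and let $\zeta_1,\dots,\zeta_m\in[-\delta^3,\delta^3]$ have sum at least $\frac13$. Keep each term independently with probability $\delta$. The sum of the kept terms has absolute value below $\delta^3$ with probability at most $3\delta$.*

*Proof.* The sum has mean at least $\delta/3$. Let $\varsigma$ be its standard deviation. If $\varsigma\le\delta^2$, then Chebyshev's inequality bounds the probability by $\varsigma^2/(\delta/6)^2\le3\delta$. Otherwise, the Berry–Esseen theorem (with constant one) bounds it by $2\delta^3/(\varsigma\sqrt{2\pi})+2\delta^3/\varsigma\le3\delta$. ∎

A *test* consists of a finite nonempty set $\Sigma$, a finite nonempty subset $\mathcal K$ of the free group on $\Sigma$, and a family $\mathcal A$ of subsets of $\mathcal K$. Given a right action of the free group on $[n]$, the point $i$ *passes* if $\{\kappa\in\mathcal K:i\cdot\kappa=i\}\in\mathcal A$.

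The test is *satisfiable* if, in some action on some $[n]$, every point passes. It is *robustly unsatisfiable* if there is a $\lambda_0>0$ such that, in every action on every $[n]$, at least $\lambda_0n$ points fail.

**Proposition 3** ([7,8]). *There is an algorithm that maps every Turing machine to a test that is satisfiable if the machine halts and robustly unsatisfiable otherwise.*

The cited papers produce a *subgroup test*, which is a finite distribution over conditions of the above kind. It has a perfect finitely described strategy if the machine halts, and sofic value less than one otherwise. Requiring all conditions of positive probability at once gives Proposition 3.

## 5. Orders Below One Half

**Theorem 1.** *Let $\alpha\in[0,\frac12)$ be rational. Consider the pairs $(P,r)$ in which $P$ is a joint PMF with positive rational entries, $r$ is rational, and $T_\alpha(P)>r$. The set of these pairs is not recursively enumerable. Neither is the set of pairs $(A,r)$ in which $A$ is a matrix of positive integers and $\widetilde R_+(A)>r$.*

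**Corollary 1.** *For the same inputs:*

1. *No algorithm approximates $T_\alpha$ to within a fixed additive constant, or $\widetilde R_+$ to within a fixed factor.*
2. *It is undecidable whether $\widetilde R_+(A)\le r$.*
3. *No algorithm finds, given $A$, an $n$ with $\operatorname{rank}_+(A^{\otimes n})^{1/n}\le2\widetilde R_+(A)$.*
4. *If $F_1,F_2,\dots$ are uniformly computable lower bounds on $\widetilde R_+$, such as spectral points, then $\sup_jF_j(A)<\widetilde R_+(A)$ for some $A$.*

In particular, these orders admit no single-letter formula that can be evaluated to arbitrary accuracy.

Theorem 1 follows from two results about a combinatorial rate. A *kernel* on a finite set $\mathcal X$ is a function $\omega\colon\mathcal X^2\to\mathbb R$ with $\omega(x,x')=-\omega(x',x)$. For words of length $n$, put $\omega_n(x,x')\triangleq\sum_i\omega(x_i,x_i')$.

A set $S\subseteq\mathcal X^n$ is *isotropic* if $\omega_n$ vanishes on $S\times S$. It is *$\epsilon$-isotropic* if some $F\colon S\to\mathbb R$ satisfies

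$$|\omega_n(x,x')-F(x)+F(x')|\le\epsilon n\qquad\forall x,x'\in S.\tag{8}$$

Let $\Theta(\omega)$ be the supremum of $\frac1n\log|S|$ over all $n$ and all isotropic $S\subseteq\mathcal X^n$. Let $\Theta_\epsilon(\omega)$ be the limit superior, as $n\to\infty$, of the largest $\frac1n\log|S|$ over $\epsilon$-isotropic $S$.

In the next two theorems, each item carries the number of the lemma that proves it.

**Theorem 2.** *Let $\omega$ be an integer-valued kernel on a set of size $d\ge2$, let $\sigma\triangleq d^2\,2^{\max|\omega|}$, and let $N\ge d$ be an integer. For every type $Q$ of words of length $N^2$, one can compute a positive rational matrix $M_Q$ such that*

$$\Delta(\omega,N)\triangleq\max_Q\Big[H(Q)+2(1-\alpha)\log\sigma-\frac{\gamma_\alpha(M_Q)}{N^2}\Big]\tag{9}$$

*satisfies:*

- (Lemma 2) $\ \Delta(\omega,N)\le(1-2\alpha)\,\Theta_{\log d}(\omega)+50\sigma/N$.
- (Lemma 3) $\ \Delta(\omega,N)\ge(1-2\alpha)\,\Theta(\omega)-50\sigma/N$.

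**Theorem 3.** *Given a test and an integer $q>2|\mathcal K|$, one can compute finite sets $\mathcal X_q$ and $\mathcal Z_q$, with $|\mathcal X_q|\ne1$, and a map $h\mapsto\omega_h$ from integer-valued kernels on $\mathcal Z_q$ to integer-valued kernels on $\mathcal X_q$, such that:*

- (Lemma 4) *If the test is satisfiable, then $\mathcal X_q\ne\emptyset$ and $\Theta(\omega_h)\ge\log(q-2|\mathcal K|)$ for all $q$ and $h$.*
- (Lemma 8) *If the test is robustly unsatisfiable, then for some $q$ and $h$, either $\mathcal X_q=\emptyset$ or $\Theta_{\log|\mathcal X_q|}(\omega_h)<\log(q-2|\mathcal K|)$.*

The factor $1-2\alpha$ arises because an all-one square covering $\ell$ diagonal entries has mass $\ell^2$. The same count underlies the change of behavior at order $\frac12$ in [1, Lemma 11]. The factor vanishes at $\alpha=\frac12$, and we do not settle the orders in $[\frac12,1)$.

## 6. Proofs

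### 6.1. The Matrices

Fix $\omega$, $N$, and $Q$ as in Theorem 2, and put

$$k\triangleq N^2,\qquad s\triangleq\sigma^{2N},\qquad\lambda\triangleq16s^4,\qquad\Lambda\triangleq\lambda(sN+1)^2.$$

Then $N\log s=2k\log\sigma$ and $\log\Lambda\le16N\log\sigma$.

Let $u$ range over $[s]^N$, and let $v$ range over the $N$-tuples of proper subsets of $[s]$. Define

$$C(u,v)\triangleq\lambda\big(|\{j:u_j\in v_j\}|-1\big)^2.$$

The count in this formula equals $\sum_j\sum_{e\in[s]}\mathbb 1\{u_j=e\}\,\mathbb 1\{e\in v_j\}$. Hence $C$ is a sum of $\Lambda$ terms of the form $\pm fg^{\mathsf T}$ with zero-one vectors $f$ and $g$. The entries of $\mathsf J+C$ are at most $\Lambda$.

Let $\mu$ be the law of $(U,V)$ under which the $N$ coordinates are independent, $U_j$ is uniform, and $V_j$ contains each element of $[s]\setminus\{U_j\}$ independently with probability $\frac13$ and does not contain $U_j$. Its marginals $\mu_U$ and $\mu_V$ are positive. Comparison with a subset that contains every element of $[s]$ with probability $\frac13$ gives $I(U_j;V_j)\le\log\frac32\le1$.

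Let $\mathcal T\subseteq\mathcal X^k$ be the type class of $Q$. For $x,y\in\mathcal T$, let $B(x,y)\triangleq2^{\omega_k(x,y)}$, so that $B(x,x)=1$. The matrix of Theorem 2 is

$$M_Q\big((x,u),(y,v)\big)\triangleq\mu_U(u)\,\mu_V(v)\big[B(x,y)+\mathbb 1\{x=y\}\,C(u,v)\big].\tag{10}$$

Apart from the weights, it equals $B\otimes\mathsf J+\mathsf I\otimes C$. We first show that decomposing a diagonal block is nearly as costly as listing its rows.

**Lemma 1.** *Let $(\mathsf J+C)^{\otimes n}=\sum_wf_wg_w^{\mathsf T}$ with $f_w,g_w\ge0$. Let $(U,V)\sim\mu^{\otimes n}$, and let $W$ have the conditional PMF $f_w(U)g_w(V)/(1+\lambda)^n$. Then*

$$I(U,V;W)\ge nN(\log s-5).$$

*Proof.* The pair $(U,V)$ has $nN$ independent coordinates. For each $j$, let $E_j$ consist of $U_j$ and a uniformly random subset of $[s]\setminus(V_j\cup\{U_j\})$, drawn with fresh randomness. Given $E_j$, the variables $U_j$ and $V_j$ are independent, $U_j$ is uniform over $E_j$, and $V_j$ is a uniform subset of $[s]\setminus E_j$. We have

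$$I(U,V;W)\ge I(U,V;W|E)\ge\sum_jI(U_j,V_j;W|E),\tag{11}$$

where the first step holds because $E-(U,V)-W$ is a Markov chain, and the second because the coordinates are independent given $E$.

Fix $j$ and the values of all $E_{j'}$ with $j'\ne j$, and drop the index $j$. Averaging $f_w$ and $g_w$ over the other coordinates shows that the PMF of $W$ given $(U,V,E)=(u,v,e)$ has the form $\bar f_w(u)\bar g_w(v)$. The other coordinates never contribute to the count in $C$, so

$$\sum_w\bar f_w(u)\bar g_w(v)=\begin{cases}1&\text{if }u\notin v,\\1/(1+\lambda)&\text{if }u\in v.\end{cases}\tag{12}$$

Put $\theta\triangleq\lambda^{-1/2}=1/(4s^2)$ and $F_w\triangleq\{u:\bar f_w(u)\ge\theta\max\bar f_w\}$. For $u\notin v$, (12) gives

$$\Pr[u\notin F_W\mid u,v]\le\theta\sum_{u'}\sum_w\bar f_w(u')\bar g_w(v)\le\theta s,$$

$$\Pr[F_W\cap v\ne\emptyset\mid u,v]\le\theta^{-1}\sum_{u'\in v}\sum_w\bar f_w(u')\bar g_w(v)\le\theta s.$$

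Thus the event $\mathcal G\triangleq\{U\in F_W,\ F_W\cap V=\emptyset\}$ fails with probability at most $1/(2s)$. The pair $(U,V)$ takes at most $2^{2s}$ values, so conditioning on the indicator of $\mathcal G$ yields

$$H(U,V|W,E)\le2+\operatorname E\big[\mathbb 1_{\mathcal G}\,(\log|F_W|+s-|E\cup F_W|)\big].$$

Since $H(U,V|E)=\operatorname E[\log|E|+s-|E|]$, we obtain

$$I(U,V;W|E)\ge\operatorname E[\log|E|]-2+\operatorname E\big[\mathbb 1_{\mathcal G}\,(|F_W\setminus E|-\log|F_W|)\big].\tag{13}$$

The variable $|E|-1$ is binomial with parameters $s-1$ and $\frac13$. Hence $\operatorname E[1/|E|]\le3/s$, and the first term in (13) is at least $\log(s/3)$ by Jensen's inequality. On $\mathcal G$, the mean of $|F_W\setminus E|$ given $(U,V,W)$ is $(|F_W|-1)/2\ge\log|F_W|-1$, so the last term is at least $-1$. Every summand in (11) is therefore at least $\log s-5$. ∎

**Lemma 2.** $\Delta(\omega,N)\le(1-2\alpha)\,\Theta_{\log d}(\omega)+50\sigma/N$.

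*Proof.* Take any decomposition of $M_Q^{\otimes n}$. Write its terms as

$$\mu_U^{\otimes n}(u)f_w(x,u)\cdot\mu_V^{\otimes n}(v)g_w(y,v),$$

and denote their masses by $m_w$. Let $X$ be uniform over $\mathcal T^n$ and independent of $(U,V)\sim\mu^{\otimes n}$. Let $W$ have the conditional PMF $f_w(X,U)g_w(X,V)/(1+\lambda)^n$. Put

$$\iota\triangleq I(U,V;W|X),\qquad r\triangleq H(W|X,U,V).$$

Lemma 1, applied to each diagonal block, gives $\iota\ge nN(\log s-5)$. The definition of $W$ gives

$$\operatorname E\big[\log\big(f_W(X,U)g_W(X,V)\big)\big]\ge-r.\tag{14}$$

We have

$$\operatorname E[\log m_W]\ge2H(X|W)-I(U;W|X)-I(V;W|X)-r\tag{15}$$

$$\ge2H(X|W)-\iota-nN-r,\tag{16}$$

where (15) follows from (14) and from (7), applied given $W$ to each of the two factors of $m_W$; and (16) holds because $I(V;W|X)\le I(U;V)+I(V;W|X,U)$. Applying (7) once more, with $H(W)=H(X)-H(X|W)+\iota+r$, we get

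$$\log\sum_wm_w^\alpha\ge n\log|\mathcal T|-(1-2\alpha)H(X|W)+(1-\alpha)(\iota+r)-\alpha nN.\tag{17}$$

To bound $H(X|W)$, we eliminate the second components. Let $\hat f_w(x)\triangleq\max_uf_w(x,u)$ and $\hat g_w(y)\triangleq\max_vg_w(y,v)$. By (10), $\hat f_w(x)\hat g_w(y)\le\Lambda^nB^{\otimes n}(x,y)$. Hence

$$H(X|W)-r\le\operatorname E\Big[\log\sum_x\hat f_W(x)\hat g_W(x)\Big]\le n\log\Lambda+\log\Phi(B^{\otimes n}),\tag{18}$$

where the first step follows from (7) and (14), and the second from (3). Since $r\ge0$, (17) and (18) imply

$$\frac1n\log\rho_\alpha(M_Q^{\otimes n})\ge\log|\mathcal T|+(1-\alpha)N\log s-5N-\log\Lambda-\frac{1-2\alpha}{n}\log\Phi(B^{\otimes n}).\tag{19}$$

Let $f$ and $g$ achieve $\Phi(B^{\otimes n})$, and let $S\triangleq\{x\in\mathcal T^n:f(x)g(x)\ge d^{-kn}\}$. Because $f(x)g(x)\le1$, we have $\Phi(B^{\otimes n})\le1+|S|$. For $x,x'\in S$,

$$\log f(x)-\log f(x')\le\log\big(f(x)g(x')\big)+kn\log d\le\omega_{kn}(x,x')+kn\log d.$$

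Swapping $x$ and $x'$ shows that $S$ is $(\log d)$-isotropic. Thus $\limsup_n\frac1n\log\Phi(B^{\otimes n})\le k\,\Theta_{\log d}(\omega)$.

The claim now follows from (9) and (19), because $\log|\mathcal T|\ge kH(Q)-d\log(k+1)$ and $d\log(k+1)+5N+\log\Lambda\le50\sigma N$. ∎

**Lemma 3.** $\Delta(\omega,N)\ge(1-2\alpha)\,\Theta(\omega)-50\sigma/N$.

*Proof.* Let $S_0\subseteq\mathcal X^{n_0}$ be nonempty and isotropic. Put $R_0\triangleq\frac1{n_0}\log|S_0|$, and let $Q_0$ be the average of the types of the words in $S_0$. Choose a type $Q$ of length $k$ with $kQ(x)\ge(k-d)Q_0(x)$ for all $x$.

We first partition $\mathcal T^n$ into isotropic sets. Consider all concatenations in which every word of $S_0$ occurs exactly $\lfloor(k-d)n/(n_0|S_0|)\rfloor$ times. A common suffix completes them to words of length $kn$ and type $Q$. These words form an isotropic set, whose size $\ell$ satisfies $\frac1n\log\ell\to(k-d)R_0$. Permuting coordinates preserves isotropy. By Proposition 1, $\mathcal T^n$ can therefore be partitioned into

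$$\chi\le(1+kn\ln d)\,2^{knH(Q)}/\ell\tag{20}$$

isotropic classes of size at most $\ell$. Fixing $n-m$ of the components gives such a partition of $\mathcal T^m$ for every $m\le n$. Within a class, $B^{\otimes m}$ equals one.

Write $\rho^\mu$ for $\rho_\alpha$ evaluated after the weights $\mu_U$ and $\mu_V$ are applied. Put $\tau\triangleq s^{(1-\alpha)N}$ and $B_{\max}\triangleq2^{k\max|\omega|}$. Then

$$\rho^\mu(C)\le\Lambda\tau,\qquad\rho^\mu(B\otimes\mathsf J)\le|\mathcal T|^2B_{\max}\le\sigma^k\le\tau,\tag{21}$$

where the first bound follows by splitting $C$ into rows, and the second by splitting $B\otimes\mathsf J$ into blocks.

Expand $(B\otimes\mathsf J+\mathsf I\otimes C)^{\otimes n}$ into $2^n$ terms. Add a fraction $2^{-n}$ of the term $(B\otimes\mathsf J)^{\otimes n}$ to each of the other terms. Up to the order of the factors, each of those becomes

$$\big(\mathsf I\otimes C^{\otimes m}+2^{-n}B^{\otimes m}\otimes\mathsf J\big)\otimes(B\otimes\mathsf J)^{\otimes(n-m)}\tag{22}$$

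for some $m\in[n]$. The leftover fraction has $\rho^\mu\le\tau^n$.

We now replace the identity matrix in (22) by a fingerprint test. Let $t\triangleq n|\mathcal T|$, and let $p$ be a prime between $t(2\Lambda)^n$ and $2t(2\Lambda)^n$. Assign distinct polynomials over $\mathbb F_p$ of degree below $t$ to the elements of $\mathcal T^m$. If $x$ and $y$ lie in the same class, let $G(x,y)$ be the fraction of points of $\mathbb F_p$ at which their polynomials agree. Otherwise, let $G(x,y)\triangleq0$. Then

$$0\le G-\mathsf I\le(2\Lambda)^{-n}B^{\otimes m}\ \text{ entrywise},\qquad\rho_\alpha(G)\le\chi p^2\ell^{2\alpha},\tag{23}$$

where the last bound follows by splitting $G$ according to the class, the evaluation point, and the value.

The first factor of (22) equals

$$G\otimes C^{\otimes m}+\big[2^{-n}B^{\otimes m}\otimes\mathsf J-(G-\mathsf I)\otimes C^{\otimes m}\big].\tag{24}$$

By (23), each block of the bracket has the form $c\,\mathsf J-c'C^{\otimes m}$ with $0\le c'\Lambda^m\le c\le B_{\max}^m$. The matrix $C^{\otimes m}$ is a sum of $\Lambda^m$ terms $\pm fg^{\mathsf T}$ with zero-one vectors. Both $\mathsf J+fg^{\mathsf T}$ and

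$$\mathsf J-fg^{\mathsf T}=(\mathbf 1-f)\mathbf 1^{\mathsf T}+f(\mathbf 1-g)^{\mathsf T}$$

have nonnegative rank at most two. So each block is a sum of at most $2\Lambda^m+1$ nonnegative rank-one matrices, each of weighted mass at most $B_{\max}^m$. By (21), the bracket has $\rho^\mu\le3(\Lambda\tau)^m$.

Combining this with (21)–(24) and summing over the $2^n$ terms gives

$$\rho_\alpha(M_Q^{\otimes n})\le2^n(\chi p^2\ell^{2\alpha}+3)(\Lambda\tau)^n.$$

By (20) and the choice of $p$,

$$\gamma_\alpha(M_Q)\le kH(Q)-(1-2\alpha)(k-d)R_0+(1-\alpha)N\log s+3+3\log\Lambda.$$

Since $dR_0+3+3\log\Lambda\le50\sigma N$, the claim follows by taking the supremum over $S_0$. ∎

### 6.2. The Kernels

Fix a test and $q>2|\mathcal K|$. Let $\mathcal B$ be a ball around the identity $1$ of the free group, of radius at least one, that contains $\mathcal K$. Define

$$\mathcal X_q\triangleq\big\{x\colon\mathcal B\to[q]\ :\ \{\kappa\in\mathcal K:x(\kappa)=x(1)\}\in\mathcal A\big\}.$$

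A letter thus names the points around one point of an action. The set $\mathcal X_q$ is invariant under permutations of $[q]$, so it is not a singleton.

For $a\in\Sigma\cup\Sigma^{-1}$, let $\mathcal B_a\triangleq\{u\in\mathcal B:au\in\mathcal B\}$. Let $\mathcal Z_q$ be the disjoint union of the sets $[q]^{\mathcal B_a}$ over $a\in\Sigma$. For each $a\in\Sigma$, a letter $x$ has two *ports*, labeled $a$ and $a^{-1}$. Their values lie in the $a$-th part of $\mathcal Z_q$:

$$z_a(x)\triangleq(x(au))_{u\in\mathcal B_a},\qquad z_{a^{-1}}(x)\triangleq(x(u))_{u\in\mathcal B_a}.$$

For any kernel $h$ on $\mathcal Z_q$, define

$$\omega_h(x,x')\triangleq\sum_{a\in\Sigma}\Big[h\big(z_a(x),z_a(x')\big)-h\big(z_{a^{-1}}(x),z_{a^{-1}}(x')\big)\Big].\tag{25}$$

**Lemma 4.** *If the test is satisfiable, then $\mathcal X_q\ne\emptyset$ and $\Theta(\omega_h)\ge\log(q-2|\mathcal K|)$.*

*Proof.* Take an action on $[n]$ in which all points pass. Consider the maps $c\colon[n]\to[q]$ with $c(i\cdot\kappa)\ne c(i)$ whenever $\kappa\in\mathcal K$ and $i\cdot\kappa\ne i$. They are the proper colorings of a graph of maximum degree at most $2|\mathcal K|$, so there are at least $(q-2|\mathcal K|)^n$ of them.

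Each defines a different word $x\in\mathcal X_q^n$ by $x_i(u)\triangleq c(i\cdot u)$. In all these words, $z_a(x_i)=z_{a^{-1}}(x_{i\cdot a})$. Since $i\mapsto i\cdot a$ is a permutation, the terms of (25) cancel when summed over $i$. The words therefore form an isotropic set. ∎

For the converse, we choose $h$ so that this is essentially the only way to obtain cancellation.

Attach the sign $+$ to the values of the ports $a\in\Sigma$, and the sign $-$ to those of the ports $a^{-1}$. For a signed value $z\in\mathcal Z_q\times\{+,-\}$, let $z^*$ be the same value with the opposite sign. We regard $\mathbb C^D$ as a real space with inner product $\langle y,y'\rangle\triangleq\operatorname{Re}\sum_j\bar y_jy_j'$, and write $\Omega$ for multiplication by $\sqrt{-1}$. An *antilinear contraction* is a real-linear map $L$ with $\|L\|\le1$ and $L\Omega=-\Omega L$.

**Lemma 5.** *Let $\eta\in(0,1)$, let $q$ be sufficiently large, and let $D\triangleq\lceil(\log|\mathcal Z_q|)^2\rceil$. There are unit vectors $\psi(z)\in\mathbb C^D$, indexed by the signed values, with $\psi(z^*)=\overline{\psi(z)}$ and the following properties:*

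1. *For every $y$ with $|y|\le1/\eta$, at most $2\eta^{-4}$ values $z$ satisfy $|\langle\psi(z),y\rangle|\ge\eta$.*
2. *For every antilinear contraction $L$, at most $12D^2\eta^{-4}$ values $z$ satisfy $|\langle\psi(z),L\psi(z')\rangle|\ge\eta$ for some $z'\ne z^*$.*

*Proof.* Draw the vectors for the positive values independently and uniformly from the unit sphere. Consider $\langle\psi(z),\psi(z')\rangle$ for $z'\ne z$, and $\langle\psi(z),L\psi(z')\rangle$ for $z'\ne z^*$ and fixed $L$.

If such an expression involves two independent vectors, then it has mean zero given either of them. If it involves only one, then it changes sign when that vector is multiplied by $\sqrt{-1}$, so it again has mean zero. It is $2$-Lipschitz in each case. By concentration on the sphere [28, Theorem 5.1.4], its absolute value is at least $t$ with probability at most $2e^{-ct^2D}$, where $c>0$ is an absolute constant.

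For large $q$, a union bound shows that, with probability close to one, all inner products between distinct vectors are at most $\eta^4/2$ in absolute value. Suppose that $j$ values satisfy the inequality in Part 1. Summing their vectors with suitable signs gives $j\eta\le\eta^{-1}(j+j^2\eta^4/2)^{1/2}$. Hence $j\le2\eta^{-4}$.

For Part 2, call $(z,z')$ *bad for $L$* if $z'\ne z^*$ and $|\langle\psi(z),L\psi(z')\rangle|\ge\eta$. Call two pairs *disjoint* if they involve no common element of $\mathcal Z_q$. The antilinear contractions have an $\eta/2$-net in operator norm of size at most $(1+4/\eta)^{2D^2}$. Disjoint pairs involve independent vectors. So the probability that some $L$ has $D^2$ disjoint bad pairs is at most

$$\Big[(1+4/\eta)^2\cdot4|\mathcal Z_q|^2\cdot2e^{-c\eta^2D/4}\Big]^{D^2},$$

which tends to zero as $q\to\infty$.

Outside this event, a maximal disjoint family yields at most $4D^2$ signed values that meet every bad pair. By Part 1 with $y=L\psi(z')$, each $z'$ is the second entry of at most $2\eta^{-4}$ bad pairs. The number of first entries is thus at most $4D^2(1+2\eta^{-4})$. ∎

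From now on, assume $d\triangleq|\mathcal X_q|\ge2$, and let $h(z,z')\triangleq\langle\psi(z,+),\Omega\psi(z',+)\rangle$ for $z,z'\in\mathcal Z_q$.

A word $x\in\mathcal X_q^n$ has $m\triangleq2|\Sigma|n$ ports $p=(i,a)$, with signed values $z_p$. Let $y(x)\triangleq(\psi(z_p))_p\in(\mathbb C^D)^m$. Conjugating both arguments negates $\langle\cdot,\Omega\,\cdot\rangle$, so

$$|y(x)|^2=m,\qquad(\omega_h)_n(x,x')=\langle y(x),\Omega y(x')\rangle.\tag{26}$$

Fix $\delta\in(0,\frac1{12}]$. For an antilinear contraction $L$ of $(\mathbb C^D)^m$ and a vector $b$ with $|b|^2\le4m$, define

$$S(L,b)\triangleq\big\{x\in\mathcal X_q^n:|y(x)-Ly(x)-b|^2\le\delta^2m\big\}.$$

**Lemma 6.** *Let $\epsilon>0$ satisfy $20D\epsilon^{1/6}\log d\le\delta^2$. Then every nonempty $\epsilon$-isotropic set $S\subseteq\mathcal X_q^n$ satisfies*

$$\log|S|\le3m+\max_{L,b}\log|S(L,b)|.$$

*Proof.* Let $X$ be uniform over $S$. Let $O\triangleq y(X)+G$, where $G$ is an independent standard Gaussian vector in $\mathbb R^{2Dm}$. By the capacity formula for the Gaussian channel, $I(X;O)\le m$. Put

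$$\hat y\triangleq\operatorname E[y(X)|O],\qquad\xi\triangleq y(X)-\hat y,\qquad\Gamma\triangleq\operatorname E[\xi\xi^{\mathsf T}].$$

The estimator $O$ has error covariance $\mathsf I$, so $\Gamma\preceq\mathsf I$. The orthogonality relation $\operatorname E[\xi O^{\mathsf T}]=0$ gives $\operatorname E[\hat yG^{\mathsf T}]=\Gamma$.

We first show that $\operatorname{tr}(\Gamma\Omega\Gamma\Omega^{\mathsf T})$ is small. Draw $X'$ afresh from the law of $X$ given $O$, and let $\varphi(G)\triangleq\operatorname E[y(X')|G]$. Then $X'$ is uniform over $S$, and $\operatorname E[|\varphi(G)|^2]\le m$. The degree-one Hermite component of $\varphi$ is $g\mapsto\Gamma g$.

Let $G_1$ and $G'$ be standard Gaussian vectors with cross-covariance $\sqrt\epsilon\,\mathsf I$, and put $G_2\triangleq\Omega^{\mathsf T}G'$. Given these, draw $X_1$ and $X_2$ independently from the laws of $X'$ given $G=G_1$ and $G=G_2$, respectively. Both are uniform over $S$. Therefore,

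$$\epsilon n\ge\operatorname E\big[\langle\varphi(G_1),\Omega\varphi(\Omega^{\mathsf T}G')\rangle\big]\tag{27}$$

$$\ge\sqrt\epsilon\,\operatorname{tr}(\Gamma\Omega\Gamma\Omega^{\mathsf T})-\epsilon m,\tag{28}$$

where (27) follows from (8) and (26) because $\operatorname E[F(X_1)]=\operatorname E[F(X_2)]$; and (28) follows from the Hermite expansion. In that expansion, degree zero contributes nothing because $\Omega$ is skew, degree one contributes the trace term, and the higher degrees contribute at most $\epsilon m$ in absolute value by the Cauchy–Schwarz inequality. Hence $\operatorname{tr}(\Gamma\Omega\Gamma\Omega^{\mathsf T})\le2\sqrt\epsilon\,m$.

Let $\theta\triangleq\epsilon^{1/6}$, and let $\Pi$ project onto the eigenspaces of $\Gamma$ with eigenvalues at least $\theta$. Since $\theta\Pi\preceq\Gamma$,

$$\|\Pi\Omega\Pi\|_{\mathrm F}^2=\operatorname{tr}(\Pi\Omega\Pi\Omega^{\mathsf T})\le2\sqrt\epsilon\,m/\theta^2=2\theta m.$$

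Set $L\triangleq\Pi-\Omega\Pi\Omega^{\mathsf T}$. This map anticommutes with $\Omega$. As a difference of two orthogonal projections, it has norm at most one. Moreover, $(L-\mathsf I)\Pi=\Omega\Pi\Omega\Pi$. Splitting $\xi$ into $\Pi\xi$ and $(\mathsf I-\Pi)\xi$ gives

$$\operatorname E\big[|(\mathsf I-L)\xi|^2\big]\le2\|\Pi\Omega\Pi\|_{\mathrm F}^2+8\operatorname{tr}\big((\mathsf I-\Pi)\Gamma\big)\le20D\theta m.$$

The vector $b\triangleq(\mathsf I-L)\hat y$ is a function of $O$ and satisfies $|b|^2\le4m$. By Markov's inequality, $\Pr[X\notin S(L,b)]\le1/\log d$. Consequently,

$$H(X|O)\le1+n+\max_{L,b}\log|S(L,b)|.$$

Adding $I(X;O)\le m$ proves the lemma. ∎

We next count words whose ports are matched. A *pattern* specifies:

- a set of *frozen* ports, together with their values;
- for every other port $(i,a)$, a *partner* port $(\pi_a(i),a^{-1})$;
- for every $i\in[n]$, a set $R_i\in\mathcal A$.

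A word $x\in\mathcal X_q^n$ *fits* the pattern if its frozen ports have the stated values, every other port has the same unsigned value as its partner, and $\{\kappa\in\mathcal K:x_i(\kappa)=x_i(1)\}=R_i$ for all $i$. The partner maps need not be injective.

**Lemma 7.** *If the test is robustly unsatisfiable, then there is a $\beta>0$, depending only on the test, such that at most $q^{(1-\beta)n}$ words fit any pattern.*

*Proof.* Choose $\beta>0$ with $2\beta(1+\sum_{\kappa\in\mathcal K}|\kappa|)<\lambda_0$, where $|\kappa|$ is the reduced length. Fix a pattern that some word $x$ fits. On the positions $(i,u)\in[n]\times\mathcal B$, take the equivalence relation generated by

$$(i,au)\sim(\pi_a(i),u)\quad\text{for all unfrozen ports }(i,a)\text{ and all }u\in\mathcal B_a,\tag{29}$$

and by $(i,\kappa)\sim(i,1)$ for $\kappa\in R_i$. Call a class *free* if it contains no position of a frozen port. A word that fits is constant on each class and is determined on the classes that are not free. It thus suffices to show that there are fewer than $(1-\beta)n$ free classes. Suppose otherwise.

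Call the positions $(i,1)$ *roots*. Within a free class, (29) can always remove the first letter of a nonempty reduced word, so every free class contains a root. Call $i$ *good* if $(i,1)$ lies in a free class that contains no other root. There are only $n$ roots, so at least $(1-2\beta)n$ points are good.

Let $i$ be good, and let $a\in\Sigma$. The port $(i,a)$ contains the position $(i,1)$ and is therefore unfrozen. With $i'\triangleq\pi_a(i)$, (29) gives $(i,1)\sim(i',a^{-1})$. Hence the port $(i',a^{-1})$ is also unfrozen, and $(i,1)\sim(\pi_{a^{-1}}(i'),1)$. Because $i$ is good, $\pi_{a^{-1}}(\pi_a(i))=i$.

Thus $\pi_a$ is injective on the good points. Extend its restriction to those points to a permutation $i\mapsto i\cdot a$. This defines an action. For every $a\in\Sigma\cup\Sigma^{-1}$, the point $\pi_a(i)$ is defined and equal to $i\cdot a$ for all but at most $2\beta n$ points $i$.

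Applying (29) letter by letter shows that all but at most $2\beta(1+\sum_\kappa|\kappa|)n$ points $i$ are good and satisfy

$$(i,\kappa)\sim(i\cdot\kappa,1)\qquad\forall\kappa\in\mathcal K.$$

Consider such a point. If $\kappa\in R_i$, then $(i\cdot\kappa,1)\sim(i,1)$, so $i\cdot\kappa=i$. Conversely, if $i\cdot\kappa=i$, then $x_i(\kappa)=x_i(1)$, so $\kappa\in R_i$. Hence $i$ passes. Fewer than $\lambda_0n$ points fail, which is a contradiction. ∎

**Lemma 8.** *If the test is robustly unsatisfiable, then for all sufficiently large $q$, either $\mathcal X_q=\emptyset$ or some integer-valued kernel $h'$ satisfies $\Theta_{\log d}(\omega_{h'})<\log(q-2|\mathcal K|)$.*

*Proof.* Take $\beta$ from Lemma 7. Choose $\delta\in(0,\frac1{12}]$ with $12\delta|\Sigma||\mathcal B|\le\beta/2$, and apply Lemma 5 with $\eta\triangleq\delta^3$.

Fix $L$ and $b$. We show that few patterns suffice to cover $S(L,b)$. The blocks $L_{pp'}$ of $L$ are antilinear contractions of $\mathbb C^D$. Since $\sum_{p'}\|L_{pp'}\|_{\mathrm F}^2\le2D$, for each $p$ at most $2D\eta^{-2}$ ports $p'$ satisfy $\|L_{pp'}\|\ge\eta$.

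Let $x\in S(L,b)$, and write $y\triangleq y(x)$ and $\zeta_{pp'}\triangleq\langle y_p,L_{pp'}y_{p'}\rangle$. All but at most $13\delta^2m$ ports $p$ satisfy

$$|y_p-(Ly)_p-b_p|\le\tfrac13\quad\text{and}\quad|b_p|\le1/\delta.$$

For these ports, $\langle y_p,b_p\rangle+\sum_{p'}\zeta_{pp'}\ge\frac23$. Assign each of them to the first of the following cases that applies.

(a) $|\langle y_p,b_p\rangle|\ge\frac13$. By Part 1 of Lemma 5, $z_p$ lies in a list of size at most $2\eta^{-4}$ determined by $b_p$.

(b) $|\zeta_{pp'}|\ge\eta$ for some $p'$. There are at most $2D\eta^{-2}$ candidates for $p'$. If $z_{p'}=z_p^*$, then we declare $p'$ the partner of $p$. Otherwise, by Part 2 of Lemma 5, $z_p$ lies in a list of size at most $12D^2\eta^{-4}$ determined by $L_{pp'}$.

(c) $|\zeta_{pp'}|<\eta$ for all $p'$, and $\sum_{p'}\zeta_{pp'}\ge\frac13$.

To treat Case (c), sample a set $\mathcal Q$ of ports, including each independently with probability $\delta$. Put $v_p\triangleq\sum_{p'\in\mathcal Q}L_{pp'}y_{p'}$. By Proposition 2, a port in Case (c) has $|\langle y_p,v_p\rangle|<\eta$ with probability at most $3\delta$. Fix $\mathcal Q$ so that $|\mathcal Q|$ plus the number of such ports is at most $4\delta m$.

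Since $\sum_p|v_p|^2\le m$, at most $\delta^2m$ ports have $|v_p|>1/\delta$. For every remaining port in Case (c), Part 1 of Lemma 5 places $z_p$ in a list of size at most $2\eta^{-4}$. This list is determined by $L$, the set $\mathcal Q$, and the values on $\mathcal Q$.

We can now describe a pattern that $x$ fits:

- Mark the ports in $\mathcal Q$ and all the exceptional ports above, and record their values. There are at most $(4\delta+14\delta^2)m\le6\delta m$ of them.
- For every other port, record its case and either its partner or its index in the relevant list. In Case (b), also record the candidate $p'$. This takes $O(\log D)$ bits per port.
- Record the sets $R_i$.

The ports whose values this description determines are the frozen ones. Here and below, implied constants do not depend on $q$ or $n$. By Lemma 7,

$$\log|S(L,b)|\le6\delta m\log|\mathcal Z_q|+O(m\log D)+|\mathcal K|n+(1-\beta)n\log q.$$

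We have $m=2|\Sigma|n$, $\ |\mathcal Z_q|\le|\Sigma|q^{|\mathcal B|}$, and $\log D=O(\log\log q)$. For $\epsilon$ as in Lemma 6, it follows that

$$\Theta_\epsilon(\omega_h)\le(1-\beta/2)\log q+O(\log\log q)<\log(q-2|\mathcal K|),\tag{30}$$

where the last step holds for all sufficiently large $q$.

Finally, choose $t\ge(\log d+2|\Sigma|)/\epsilon$, and obtain $h'$ by rounding $th$ toward zero. Then $h'$ is an integer-valued kernel, and $|\omega_{h'}-t\omega_h|\le2|\Sigma|$. Every $(\log d)$-isotropic set for $\omega_{h'}$ is therefore $\epsilon$-isotropic for $\omega_h$. The claim follows from (30). ∎

### 6.3. The Reduction

*Proof of Theorem 1.* Suppose that the first set in the theorem is recursively enumerable. By (6), we can then list rational lower bounds converging to $\gamma_\alpha(M)$ for every positive rational matrix $M$. The maximum in (9) is over finitely many types, so we can also list upper bounds converging to $\Delta(\omega,N)$.

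Given a Turing machine, compute its test by Proposition 3. Search in parallel over all $q>2|\mathcal K|$, all integer-valued kernels $h$ on $\mathcal Z_q$, and all $N\ge|\mathcal X_q|$. Stop if $\mathcal X_q$ is empty, or if one of the upper bounds certifies that

$$\Delta(\omega_h,N)<(1-2\alpha)\log(q-2|\mathcal K|)-50\sigma/N.\tag{31}$$

If the machine halts, then the search never stops, by Lemmas 3 and 4. If it does not halt, take $q$ and the integer-valued kernel from Lemma 8. Either $\mathcal X_q$ is empty or, by Lemma 2 and because $1-2\alpha>0$, (31) holds for all sufficiently large $N$. So the search stops.

The set of machines that do not halt would thus be recursively enumerable, which is false. The statement about $\widetilde R_+$ is the case $\alpha=0$, because $\widetilde R_+$ is invariant under positive scaling. ∎

*Proof of Corollary 1.* We have $T_\alpha(P^{\otimes j})=j\,T_\alpha(P)$. An algorithm with a fixed additive error, applied to Kronecker powers, would therefore compute $T_\alpha$ to any accuracy, contradicting Theorem 1. This proves Part 1, with $\alpha=0$ giving the claim about $\widetilde R_+$. Part 3 follows from Part 1 because $\operatorname{rank}_+$ is computable [12]. If Part 2 or Part 4 failed, then the pairs with $\widetilde R_+(A)>r$ would be recursively enumerable. ∎
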